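# Shorter trees force ladders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conant and Terry proved that a function with a $(\binom{2k}{k}-1,2\delta)$-tree has a $(k,\delta)$-ladder, and asked whether height $O(2^k)$ suffices. We prove that height $(2-c)^k$ suffices for large $k$. We also show that exponential height is necessary at every scale below $3\delta$, while height $k^{O(\log k)}$ suffices at scale $3\delta$. For binary relations we replace Hodges' exponential bound by $O(k^2\log k)$. Thus Littlestone dimension is polynomially bounded in threshold dimension.

## 1. Introduction

Fix a height $t$. Binary strings of length less than $t$ are *nodes*, and those of length $t$ are *leaves*. We write $\preceq$ for the prefix order, $\sigma\wedge\eta$ for the longest common prefix, and $\eta_{\le j}$ for the prefix of length $j$. The *level* of a node is its length. Throughout, $\log=\log_2$.

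Let $f:X\times Y\to[0,1]$. We use the definitions of [CT].

- A *$(t,\delta)$-tree* consists of $x_\sigma\in X$ and $r_\sigma\in[0,1]$ for each node $\sigma$, and $y_\eta\in Y$ for each leaf $\eta$. We require $f(x_\sigma,y_\eta)\le r_\sigma$ if $\sigma0\preceq\eta$, and $f(x_\sigma,y_\eta)\ge r_\sigma+\delta$ if $\sigma1\preceq\eta$.
- A *$(k,\delta)$-ladder* consists of $x_i\in X$, $y_i\in Y$ and $r_i\in[0,1]$ for $1\le i\le k$. We require $f(x_i,y_j)\ge r_i+\delta$ if $i\le j$, and $f(x_i,y_j)\le r_i$ if $i>j$.

For a relation $E\subseteq X\times Y$, a *$t$-tree* and a *$k$-ladder* are these objects for $f=\mathbf 1_E$ and $\delta=1$. Consider the class of sets $\{x:(x,y)\in E\}$, for $y\in Y$. The largest tree height is its Littlestone dimension, and the largest ladder length is its threshold dimension. By the VC dimension of $E$ we mean that of this class.

Let $T_\rho(k)$ be the least $t$ such that, for every $\delta>0$, every function with a $(t,\rho\delta)$-tree has a $(k,\delta)$-ladder. It is nonincreasing in $\rho$.

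### Previous results

Improving bounds that follow from Daskalakis–Golowich [DG] and Anderson–Benedikt [AB], Conant and Terry [CT, Theorem 1.11] proved
$$T_2(k)\le\binom{2k}{k}-1\sim \frac{4^k}{\sqrt{\pi k}}.$$
They showed that the ratio $2$ cannot be lowered [CT, Proposition 3.4], and asked whether $T_2(k)=O(2^k)$ [CT, Question 3.3]. I know of no better earlier bound for any fixed $\rho\ge2$.

For relations, Hodges [H], quantifying a theorem of Shelah, proved that a $(2^{k+1}-2)$-tree yields a $k$-ladder. To my knowledge no subexponential bound was known. Recently Hatami and Lalov [HL] showed that a class of dual Littlestone dimension $D$ has Littlestone dimension at most $\frac32\cdot 9^D$.

### New results

**Theorem 1.** There is an absolute constant $c>0$ such that, for all large $k$ and all $2\le\rho<3$,
$$2^{\lfloor k/2\rfloor/4}<T_\rho(k)\le T_2(k)\le(2-c)^k .$$

This answers the question of Conant and Terry affirmatively. The exponential behaviour ends exactly at ratio $3$.

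**Theorem 2.** For all large $k$, we have $T_3(k)\le k^{3\lceil\log k\rceil+5}$.

**Theorem 3.** Let $k\ge2$ and $d\ge1$. If a relation of VC dimension at most $d$ has a tree of height $16k\lceil140\,d\log(dk)\rceil$, then it has a $k$-ladder.

**Corollary 4.** In every relation, a tree of height $O(k^2\log k)$ forces a $k$-ladder. Every class of dual Littlestone dimension $D\ge 1$ has Littlestone dimension $O(D\,4^D)$.

*Proof.* A shattered set of size $k$ gives a $k$-ladder, so we may take $d=k$ in Theorem 3. For the second statement take $k=2^{D+1}$. A $k$-ladder, reversed, is a ladder in the dual relation, and binary search turns it into a dual tree of height $D+1$. ∎

I do not determine the optimal base in Theorem 1, and I do not claim that the bounds in Theorems 2 and 3 are sharp.

Earlier proofs add one rung of the ladder at a time. The main new tool for Theorems 1 and 2 is Lemma 7, which allows two whole ladders to be joined at polynomial cost. Theorem 1 also adapts the Ramsey-theoretic book algorithm of Balister et al. [B+], which developed from the work of Campos, Griffiths, Morris and Sahasrabudhe [CGMS]. The proof of Theorem 3, in Section 6, is independent of the rest.

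## 2. Preliminaries

A *$\rho$-tree* is a real function $g$ on pairs (node, leaf) such that $g(x,y)\le0$ if $x0\preceq y$, and $g(x,y)\ge\rho$ if $x1\preceq y$.

A *ladder* of length $n$ in it consists of nodes $x_i$, leaves $y_i$ and values $r_i\in[0,\rho-1]$, for $1\le i\le n$, such that $g(x_i,y_j)\ge r_i+1$ for $i\le j$ and $g(x_i,y_j)\le r_i$ for $i>j$. In Sections 2–5, an *$r$-ladder* means a ladder all of whose values equal $r$.

A $(t,\rho\delta)$-tree for $f$ gives the $\rho$-tree $g(\sigma,\eta)=(f(x_\sigma,y_\eta)-r_\sigma)/\delta$. A ladder of length $k$ for $g$ gives a $(k,\delta)$-ladder for $f$. So it suffices to study $\rho$-trees.

A *subtree* of height $0$ is a leaf. A subtree of height $s+1$ consists of a node $x$ and two subtrees of height $s$, made of extensions of $x0$ and of $x1$ respectively. The restriction of $g$ to a subtree is again a $\rho$-tree.

**Observation 5.** Let $x_1,\dots,x_n$ be nodes and $y_1,\dots,y_{n+1}$ leaves.

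1. Suppose $x_l0\preceq y_m$ for $l<m$, and $g(x_l,y_m)\ge1$ for $l\ge m$. Then $(x_n,\dots,x_1)$ and $(y_n,\dots,y_1)$ form a $0$-ladder.
2. Suppose $x_l1\preceq y_m$ for $l<m$, and $g(x_l,y_m)\le\rho-1$ for $l\ge m$. Then $(x_1,\dots,x_n)$ and $(y_2,\dots,y_{n+1})$ form a $(\rho-1)$-ladder.

The next lemma is a form of Littlestone's mistake-bound argument [L].

**Lemma 6.** Let $s\ge1$, and let $A$ contain at least a $2^{-s}$ fraction of the leaves of a complete binary tree. Let $U$ be a set of nodes containing at least $8s$ prefixes of each leaf in $A$. Then some subtree of height $s$ has its nodes in $U$ and its leaves in $A$.

*Proof.* Let $R(v)$ be the greatest height of a subtree made of extensions of $v$, with nodes in $U$ and leaves in $A$. Put $R(v)=-1$ if there is none. Then $R$ is nonincreasing along branches.

At each $x\in U$, mark one child minimizing $R$. If $R(x)\ge0$, the marked child has strictly smaller $R$. So if $R<s$ at the root, the branch to any leaf in $A$ takes fewer than $s$ marked children.

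A uniformly random branch meets at least $8s$ nodes of $U$ and takes fewer than $s$ marked children with probability at most
$$\Pr[\mathrm{Bin}(8s,\tfrac12)<s]\le e^{-9s/4}<2^{-s},$$
by Hoeffding's inequality. This contradicts the size of $A$. ∎

## 3. Joining ladders

**Lemma 7.** Let $k$ be sufficiently large, $\rho\ge2$ and $s\ge k^5$. Let $S$ be a $\rho$-tree of height $k^3s$ with no $0$-ladder of length $k$ and no $(\rho-1)$-ladder of length $k$. Then $S$ has a subtree $S'$ of height $s$ with the following property.

For every set $X'$ of at most $k$ nodes of $S'$ and every set $Y'$ of at most $k$ leaves of $S'$, there is a subtree $S''$ of $S$ of height $s$ such that
$$
\begin{aligned}
g(x,y)&>\rho-1&&\text{for all }x\in X'\text{ and all leaves }y\text{ of }S'',\\
g(x,y)&<1&&\text{for all nodes }x\text{ of }S''\text{ and all }y\in Y'.
\end{aligned}\tag{1}
$$

*Proof.* Put $w=2^{10}ks$. Passing to a subtree, assume that the height is $t=4kw=2^{12}k^2s$. Divide the levels into $4k$ consecutive blocks of $w$ levels.

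**Step 1: many tuples receive both a high and a low value from every leaf.** For a leaf $a$, let $V_{i,u}(a)$ be the set of nodes $x$ in block $i$ with $xu\preceq a$. Call $a$ *balanced* if all these sets have size at least $w/4$. Since $8ke^{-w/8}\le\frac12$, at least half of the leaves are balanced.

Fix a balanced $a$, and choose $z_{i,u}\in V_{i,u}(a)$ uniformly and independently. Call an index $i$ *high* if some leaf $y\succeq a_{\le(i-1)w}$ satisfies $g(z_{j,u},y)\ge1$ for all $j\ge i$ and both $u$. Define *low* in the same way, with the inequality $g(z_{j,u},y)\le\rho-1$.

Suppose $i_1<\dots<i_k$ were high. Apply Observation 5(1) to the nodes $z_{i_l,0}$, the witnessing leaves, and $y_{k+1}=a$. This gives a $0$-ladder of length $k$. Likewise, $k$ low indices give a $(\rho-1)$-ladder of length $k$, using the nodes $z_{i_l,1}$.

So fewer than $2k$ indices are high or low. Hence some index $i(a)$ is neither, with probability at least $\frac12$.

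By averaging, there are an index $i$ and a string $\sigma$ of length $(i-1)w$ such that
$$A=\{a\succeq\sigma: a\text{ is balanced and }i(a)=i\}$$
contains at least a $1/(8k)$ fraction of the leaves extending $\sigma$.

For $a\in A$, list the sets $V_{j,u}(a)$ with $j\ge i$ as $V_1,\dots,V_n$, where $n\le8k$. Call a tuple in $V_1\times\dots\times V_n$ *mixed* if, for every leaf $b\succeq\sigma$, it meets both sets
$$\{x:g(x,b)<1\}\quad\text{and}\quad\{x:g(x,b)>\rho-1\}.\tag{2}$$
By the choice of $i$, at least half of the tuples are mixed.

**Step 2: a short list of large sets.** We claim that each $a\in A$ has a family $\mathcal F_a$ of at most $w^{8k}$ sets with these properties:

- each member consists of at least $8s$ nodes $x$ with $\sigma\preceq x\preceq a$;
- for every leaf $b\succeq\sigma$, each of the two sets in (2) contains a member of $\mathcal F_a$.

We use a fingerprint argument, in the spirit of the hypergraph container method. For a partial tuple $z\in V_1\times\dots\times V_j$, let $p(z)$ be the probability that a uniform completion of $z$ is mixed. Put $\gamma=1/(32k)$. For $0\le j<n$ define
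$$F(z)=\{x\in V_{j+1}:p(z,x)\ge p(z)-\gamma\}.$$
Let $\mathcal F_a$ consist of these sets. There are at most $w^{8k}$ of them.

If $p(z)\le\gamma$, then $F(z)=V_{j+1}$. Otherwise, averaging over $x$ gives $p(z)\le |F(z)|/|V_{j+1}|+p(z)-\gamma$. In both cases $|F(z)|\ge\gamma w/4=8s$.

Suppose one of the sets $Z$ in (2) contains no $F(z)$. Starting from the empty tuple, repeatedly append an element of $F(z)\setminus Z$. The resulting full tuple has $p\ge\frac12-8k\gamma>0$, so it is mixed. But it avoids $Z$, a contradiction. This proves the claim.

**Step 3: dependent random choice** (see [FS] for the method). Choose $F^+(a),F^-(a)\in\mathcal F_a$ uniformly and independently, for all $a\in A$. Let $G$ be the set of pairs $(a,b)\in A^2$ such that
$$g(x,b)>\rho-1\ \text{ for all }x\in F^+(a),\qquad g(x,a)<1\ \text{ for all }x\in F^-(b).$$
By Step 2, each pair lies in $G$ with probability at least $2^{-L}$, where $L=16k\log w$. Fix choices for which $|G|\ge2^{-L}|A|^2$.

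Put $q=2^{14}k^3$, so that $qs/2=2kt$. Call $(a_1,\dots,a_{2k})\in A^{2k}$ *poor* if fewer than $2^{-L-s/2}|A|$ elements $b$ satisfy $(a_j,b)\in G$ for all $j$.

Choose $b_1,\dots,b_q\in A$ uniformly and independently, and let $N=\{a:(a,b_j)\in G\text{ for all }j\}$. By convexity, $\mathbb E|N|\ge2^{-qL}|A|$. The expected number of poor tuples in $N^{2k}$ is at most
$$2^{2kt}\,2^{-qL-qs/2}=2^{-qL}.$$
Delete one element of each poor tuple. Since $|A|\ge2$, some outcome gives a set $A'\subseteq A$ with no poor tuple and $|A'|\ge2^{-qL-1}|A|$.

We have $qL=2^{18}k^4\log(2^{10}ks)$ and $s\ge k^5$. So for large $k$,
$$qL+1+\log(8k)\le s/2.\tag{3}$$
Apply Lemma 6 to the tree of extensions of $\sigma$. It gives a subtree $S'$ of height $s$ with leaves in $A'$ and nodes in $\bigcup_{a\in A'}F^+(a)$.

Now let $X'$ and $Y'$ be given. For each $x\in X'$ choose $a_x\in A'$ with $x\in F^+(a_x)$. Let $B$ be the set of $b$ such that $(a,b)\in G$ for every $a\in Y'\cup\{a_x:x\in X'\}$. Since $A'$ has no poor tuple, $|B|\ge2^{-L-s/2}|A|$.

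By (3) and Lemma 6, there is a subtree $S''$ of height $s$ with leaves in $B$ and nodes in $\bigcup_{b\in B}F^-(b)$. The definition of $G$ gives (1). ∎

**Proof of Theorem 2.** Let $J=\lceil\log k\rceil$. Suppose a $3$-tree of height $k^{3J+5}$ has no ladder of length $k$. We show by induction on $j\le J$ that every subtree of height $k^{3j+5}$ has a $1$-ladder of length $2^j$. The case $j=J$ is then a contradiction.

For $j=0$, take the root of the subtree and a leaf on its $1$-side. For the step from $j<J$ to $j+1$, apply Lemma 7 with $s=k^{3j+5}$. Take a $1$-ladder of length $2^j\le k$ in $S'$, and let $X',Y'$ be its nodes and leaves. Take another such ladder in the resulting $S''$. By (1) with $\rho=3$, the first followed by the second is a $1$-ladder of length $2^{j+1}$. ∎

## 4. A Ramsey bound along one branch

**Proposition 8.** There is $c_0>0$ such that the following holds for all large $k$. If $a,b\ge1$ and $a+b=k$, then every $2$-tree of height $t=\lceil2^ke^{-c_0k}\rceil$ has a $0$-ladder of length $a$ or a $1$-ladder of length $b$.

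The proof follows the book algorithm of [B+]. We must additionally choose levels in increasing order and control the direction of the branch, so we give the whole argument. We quote only the following result.

**Geometric lemma** ([B+, Lemma 3.1], with $r=2$). Let $U,U'$ be independent, identically distributed random elements of a finite set $P$, and let $\psi_0,\psi_1:P\to\mathbb R^n$. There are $\lambda\ge-1$ and $v\in\{0,1\}$ such that
$$\Pr\big[\langle\psi_v(U),\psi_v(U')\rangle\ge\lambda,\ \ \langle\psi_{1-v}(U),\psi_{1-v}(U')\rangle\ge-1\big]\ \ge\ \theta(\lambda):=3^{-8}e^{-12\sqrt{\lambda+1}}.$$

*Proof of Proposition 8.* Fix a sufficiently small absolute constant $\varepsilon>0$. Put $c_0=\varepsilon^2/2$, and let $k$ be large in terms of $\varepsilon$. Suppose neither ladder exists.

**Step 1: choosing a branch.** Given a leaf $\eta$, let $y_i$ be the leaf obtained by padding $\eta_{\le i}$ with zeros. For levels $i<j$, put $\chi(i,j)=0$ if $g(\eta_{\le j},y_i)\ge1$, and $\chi(i,j)=1$ otherwise. For a nonempty set $I$ of levels, let
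$$N_u(I)=\{j>\max I:\chi(i,j)=u\text{ for all }i\in I\}.$$

Put $h=k^2+2$. We fix $\eta$ with the following property:

> Whenever $1\le |I|\le k$ and $|N_u(I)|\ge h$, one of the first $h$ elements $j$ of $N_u(I)$ has $\eta_{j+1}=u$.

Such a leaf exists. Indeed, whether $j\in N_u(I)$ is determined by $\eta_{\le j}$. So for uniformly random $\eta$, each pair $(I,u)$ fails with probability at most $2^{-h}$. There are at most $2t^k\le2^{k^2+1}$ pairs.

A *$u$-comb* of length $n$ is a sequence of levels $i_1<j_1<\dots<i_n<j_n$ such that $\chi(i_l,j_m)=u$ for all $l\le m$, and $\eta_{j_m+1}=u$ for all $m$. It gives a $u$-ladder of length $n$: apply Observation 5 to the nodes $\eta_{\le j_m}$ and the leaves $y_{i_1},\dots,y_{i_n},\eta$. Thus every $0$-comb is shorter than $a$, and every $1$-comb is shorter than $b$.

A set $W$ of levels *follows* this comb if $W\subseteq N_u(\{i_1,\dots,i_n\})$ and all its elements exceed $j_n$. Every set follows the empty comb. The choice of $\eta$ gives an extension rule.

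> **(E)** Suppose $W$ follows a $u$-comb of length $n$. Let $i\in W$, and let $W'\subseteq W\cap N_u(\{i\})$ have size at least $h$. Then $W'$, with its first $h$ elements removed, follows a $u$-comb of length $n+1$.

To see this, append to the comb the level $i$ and a suitable level $j$ among the first $h$ elements of $N_u(\{i_1,\dots,i_n,i\})$.

**Step 2: the Erdős–Szekeres bound.** Say that $W$ has *demand* $(d_0,d_1)$ if it follows a $0$-comb of length $a-d_0$ and a $1$-comb of length $b-d_1$. Both coordinates of a demand are positive, even when $W$ is empty. Write $d=d_0+d_1\le k$.

Let $F(d_0,d_1)=(2h+1)\big(\binom d{d_0}-1\big)$. This vanishes when a coordinate is zero, and otherwise
$$F(d_0,d_1)=F(d_0-1,d_1)+F(d_0,d_1-1)+2h+1.$$
If $|W|\ge F(d_0,d_1)$, apply (E) with $i=\min W$. In one of the two colours, it produces a set satisfying the same inequality with one coordinate of the demand reduced by one. Repeating reaches a zero coordinate, which is impossible. Hence $|W|<F(d_0,d_1)$, and Hoeffding's inequality gives
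$$|W|\le3h\,2^d\exp\!\Big(-\frac{(d_0-d_1)^2}{2k}\Big).\tag{4}$$

**Step 3: balancing degrees.** Choose a set $W$ and a demand for it, with $d$ minimal subject to
$$|W|\ge2^d\exp\big(\varepsilon(k-d)-c_0k\big).\tag{5}$$
The set of all levels, with demand $(a,b)$, satisfies (5), so this choice is possible.

Comparing (4) and (5) gives $\varepsilon(k-d)+(d_0-d_1)^2/(2k)\le\varepsilon^2k$. Therefore
$$d\ge(1-\varepsilon)k,\qquad|d_0-d_1|\le2\varepsilon k.\tag{6}$$
Let $P$ consist of the first $\lfloor\varepsilon|W|\rfloor$ elements of $W$, and let $Q=W\setminus P$. Then $|P|\ge2^{k/2}$.

Suppose some $i\in P$ had at least $(\frac12+\varepsilon)|W|$ neighbours of one colour in $Q$. Then (E) would give a set of size at least $e^\varepsilon|W|/2$ and total demand $d-1$, contradicting minimality. So each $i\in P$ has at least $(\frac12-2\varepsilon)|Q|$ neighbours of each colour in $Q$.

**Step 4: the book algorithm.** Put
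$$\tau=\lceil30\varepsilon k\rceil,\qquad p=\tfrac12-3\varepsilon,\qquad L=\ln(4/\varepsilon),\qquad\lambda_0=2L/\varepsilon.$$
Start with $Q_0=Q_1=Q$. We repeatedly shrink $P,Q_0,Q_1$, always keeping $P\cup Q_u$ following a $u$-comb. Initially these combs are the ones followed by $W$.

At each stage let
$$p_u=\min_{i\in P}\frac{|N_u(\{i\})\cap Q_u|}{|Q_u|},\qquad q_u=p_u-p.$$
Initially $q_u\ge\varepsilon$. For $i\in P$, choose $M_u(i)\subseteq N_u(\{i\})\cap Q_u$ of size exactly $p_u|Q_u|$, and put
$$\psi_u(i)=\frac{\mathbf 1_{M_u(i)}-p_u\mathbf 1_{Q_u}}{\sqrt{p_uq_u|Q_u|/\tau}}.$$
Expanding the inner product shows that $\langle\psi_u(i),\psi_u(i')\rangle\ge\mu$ is equivalent to
$$|M_u(i)\cap M_u(i')|\ge(p_u+\mu q_u/\tau)\,|M_u(i)|.\tag{7}$$

Apply the geometric lemma to the uniform distribution on $P$, obtaining $\lambda$ and $v$. Its event is symmetric in $U,U'$. So there are $i\in P$ and a set $P'\subseteq P$ of at least $(\theta(\lambda)|P|-1)/2$ levels greater than $i$ such that, for all $i'\in P'$:

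- (7) holds with $\mu=-1$ in both colours;
- (7) holds with $\mu=\lambda$ in colour $v$.

Now make one of two moves.

- *Extension, if $\lambda\le\lambda_0$.* Let $u$ be a majority colour of $\chi(i,\cdot)$ on $P'$. Replace $P$ by $P'\cap N_u(\{i\})$ with its first $h$ elements removed, and replace $Q_u$ by $M_u(i)$. By (E), the $u$-comb grows by one. The new $q_u$ is at least $(1-1/\tau)q_u$.
- *Boost, if $\lambda>\lambda_0$.* Replace $P$ by $P'$ and $Q_v$ by $M_v(i)$. The new $q_v$ is at least $(1+\lambda/\tau)q_v$.

In either move, the value of $q$ in the other colour does not decrease. Stop when one colour has had $\tau$ extensions.

We check that $P$ never becomes empty. As long as it is nonempty, the inequality $(1-1/\tau)^\tau\ge\frac14$ gives
$$1\ge q_u\ge\frac\varepsilon4\prod_{\text{boosts in colour }u}(1+\lambda/\tau).\tag{8}$$
By (7) and (8), every $\lambda$ supplied by the geometric lemma is at most $4\tau/\varepsilon$.

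For $\lambda_0<\lambda\le4\tau/\varepsilon$ we have
$$\ln(1+\lambda/\tau)\ge\frac{\sqrt{\lambda_0\lambda}}{2\tau}.$$
If $\lambda\le\tau$, this follows from $\ln(1+x)\ge x/2$ on $[0,1]$. If $\lambda>\tau$, the right side is at most $\sqrt{\lambda_0/(\varepsilon\tau)}\le\ln2$ for large $k$.

By (8), the boosts in each colour therefore satisfy
$$\sum\sqrt\lambda\le\frac{2\tau L}{\sqrt{\lambda_0}}=\varepsilon\tau\sqrt{\lambda_0}.$$
In particular each colour has at most $\varepsilon\tau$ boosts. The completed moves together with the next one number at most $3\tau$.

A move replaces $|P|$ by at least $\theta(\lambda)|P|/4-h-1$. The product of the factors $\theta(\lambda)/4$, over the completed moves and the next one, is at least
$$\exp\big(-O(\tau\sqrt{\lambda_0}+\sqrt{\tau/\varepsilon})\big)=\exp\big(-O(k\sqrt{\varepsilon L}+\sqrt k)\big)\ge2^{-k/4}.$$
Here the implied constants are absolute, and the last inequality holds because $\varepsilon$ is small. So after the next move $|P|\ge2^{k/4}-3\tau(h+1)>0$, as required.

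**Step 5: the contradiction.** The algorithm ends with $\tau$ extensions in some colour $u$. The set $Q_u$ follows the extended $u$-comb. Being a subset of $W$, it also follows the original comb of the other colour. So it has the demand of $W$ with $d_u$ reduced by $\tau$.

The set $Q_u$ was shrunk at most $(1+\varepsilon)\tau$ times, each time retaining at least a fraction $p$. For small $\varepsilon$ we have $p^{1+\varepsilon}\ge\frac12e^{-8\varepsilon}$. So (5) gives
$$|Q_u|\ge p^{(1+\varepsilon)\tau}|Q|\ge\tfrac12\,2^{d-\tau}e^{-8\varepsilon\tau-c_0k}.$$
Applying (4) to $Q_u$ and using (6), we get
$$\frac{(\tau-2\varepsilon k)^2}{2k}\le8\varepsilon\tau+c_0k+\ln(6h).$$
The left side is at least $392\varepsilon^2k$. The right side is at most $241\varepsilon^2k$ for large $k$. This is a contradiction. ∎

## 5. Proof of Theorem 1

### Upper bound

Let $J=\lceil\log k\rceil$ and $s=\lceil(2e^{-c_0})^{k+1}\rceil$, so that $s\ge k^5$ for large $k$. Suppose a $2$-tree of height $k^{3J}s$ has no ladder of length $k$.

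We perform a binary search. For each $j=0,\dots,J$, we find a subtree of height $k^{3(J-j)}s$ and integers $0\le l<r\le k$ such that:

- $r-l\le2^{J-j}$;
- the subtree has no $0$-ladder of length $r$ and no $1$-ladder of length $k-l$.

For $j=0$, take $l=0$ and $r=k$. For the induction step, if $r-l=1$, pass to any subtree of the next height. Otherwise put $m=\lfloor(l+r)/2\rfloor$, and apply Lemma 7 to obtain a subtree $S'$ of the next height.

If $S'$ has no $0$-ladder of length $m$, pass to $S'$ and replace $r$ by $m$.

If it has one, let $X',Y'$ be its nodes and leaves, and take the corresponding $S''$. By (1) with $\rho=2$, this $0$-ladder followed by any $1$-ladder in $S''$ is a ladder. So $S''$ has no $1$-ladder of length $k-m$. Pass to $S''$ and replace $l$ by $m$.

At the end the subtree has height $s$, and $r+(k-l)=k+1$. This contradicts Proposition 8. Hence
$$T_2(k)\le k^{3\lceil\log k\rceil}\big\lceil(2e^{-c_0})^{k+1}\big\rceil\le(2-c)^k$$
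for a suitable $c>0$ and all large $k$.

### Lower bound

We combine the example of [CT, Proposition 3.4] with Erdős's random colouring. Let $n=\lfloor k/2\rfloor\ge3$ and $t=\lfloor2^{n/4}\rfloor$. Choose $\chi(i,j)\in\{1,2\}$ uniformly and independently for $0\le i<j<t$. Define
$$\phi(\sigma,\eta)=\begin{cases}0&\text{if }\sigma0\preceq\eta,\\3&\text{if }\sigma1\preceq\eta,\\\chi(|\sigma\wedge\eta|,|\sigma|)&\text{otherwise.}\end{cases}$$
Put $f=\phi/3$ and $\delta=1/\rho>1/3$. Then $f$ has a $(t,\rho\delta)$-tree.

Suppose $(x_i),(y_i)$ form a $(k,\delta)$-ladder. In each row $i\ge2$, the entries $\phi(x_i,y_j)$ with $j\ge i$ exceed those with $j<i$ by at least $2$. So either all entries with $j<i$ equal $0$, or all entries with $j\ge i$ equal $3$. At least $n$ rows are of the same kind.

- For rows $i_1<\dots<i_n$ of the first kind, put $u=0$, $z_0=y_1$ and $z_m=y_{i_m}$.
- For rows $i_1>\dots>i_n$ of the second kind, put $u=1$, $z_0=y_k$ and $z_m=y_{i_m-1}$.

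In both cases put $\sigma_m=x_{i_m}$. Then $\sigma_mu\preceq z_l$ for $l<m$, and $|\phi(\sigma_m,z_l)-3u|\ge2$ for $l\ge m$.

Let $j_m=|\sigma_m|$ and $e_l=|z_l\wedge z_0|$. Since $\sigma_mu\preceq z_0$, we have $e_l>j_m$ exactly when $l<m$. Thus
$$j_1\ge e_1>j_2\ge e_2>\dots>j_n\ge e_n.$$
For $l>m$, it follows that $|\sigma_m\wedge z_l|=e_l<j_m$, and hence $\chi(e_l,j_m)=2-u$.

These are $\binom n2$ conditions on distinct pairs. They are determined by $u$ and the sets $\{e_2,\dots,e_n\}$ and $\{j_1,\dots,j_{n-1}\}$. So a ladder exists with probability at most
$$2\binom t{n-1}^2\,2^{-\binom n2}\le\tfrac12\,t^{2(n-1)}\,2^{-n(n-1)/2}\le\tfrac12.$$
Therefore $T_\rho(k)\ge t+1>2^{n/4}$. ∎

## 6. Proof of Theorem 3

Put $m=16k$, $w=\lceil140\,d\log(dk)\rceil$, $t=mw$ and $\varepsilon=m^{-3}$. Since $t\le2^{12}(dk)^2\le(dk)^{14}$, we have $t^{5d}\le2^{w/2}$.

View the given tree as a $\{0,1\}$-valued function $g$ on pairs (node, leaf), with $g(x,y)=u$ whenever $xu\preceq y$. The functions $g(\cdot,y)$ form a class of VC dimension at most $d$.

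We sample a smaller tree in which the value of a node on a leaf is, with high probability, determined where their branches separate. A random left-to-right ordering of that tree then exposes a ladder.

**Step 1: clustering leaves.** Let $B$ be a nonempty set of leaves. Call leaves $y,y'$ *$B$-close* if at most $\varepsilon|B|$ members of $B$ have a proper prefix $x$ with $g(x,y)\ne g(x,y')$.

We claim that $B$ has a partition $\mathcal P(B)$ into at most $2^{w/2}$ classes, each consisting of pairwise $B$-close leaves.

Sample $2t/\varepsilon$ members of $B$ uniformly and independently, and let $Z$ be the set of their proper prefixes. A pair of leaves that is not $B$-close agrees on all of $Z$ with probability at most $e^{-2t}$. There are at most $4^t$ pairs, so some sample distinguishes all such pairs.

Partition $B$ according to the restriction of $g(\cdot,y)$ to $Z$. We have $|Z|\le2t^2m^3<t^5$. By the Sauer–Shelah lemma there are at most $(|Z|+1)^d\le t^{5d}\le2^{w/2}$ classes. This proves the claim.

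Since $\varepsilon<1$, closeness also gives:

> **(P)** If every leaf in $B$ extends the node $x$, then $g(x,\cdot)$ is constant on each class of $\mathcal P(B)$.

**Step 2: choosing levels.** Let $a$ be a uniformly random leaf, and let $H$ denote Shannon entropy in bits. We identify a partition of the leaves with the random cell containing $a$.

Let $\mathcal A_0$ be the trivial partition. For $j=0,\dots,m-1$, do the following.

- Choose $\ell_j\in[jw,(j+1)w)$ to maximize $H(a_{\ell_j+1}\mid a_{\le\ell_j},\mathcal A_j)$. Call the maximum $h_j$.
- Let $\mathcal B_j$ be the refinement of $\mathcal A_j$ by the prefix of length $\ell_j$.
- Obtain $\mathcal A_{j+1}$ by splitting each $B\in\mathcal B_j$ according to $\mathcal P(B)$.

Put $\Phi_j=H(a_{\le jw},\mathcal A_j)$. The chain rule and Step 1 give $\Phi_{j+1}\le\Phi_j+wh_j+w/2$. Since $\Phi_0=0$ and $\Phi_m=mw$, we get $\sum_jh_j\ge m/2$.

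Let $\pi_j=\Pr[a_{\ell_j+1}=1\mid\mathcal B_j]$. The binary entropy of $\pi$ is at most $2\sqrt{\pi(1-\pi)}$. So two applications of Cauchy–Schwarz give
$$\sum_j\mathbb E[2\pi_j(1-\pi_j)]\ge\tfrac12\sum_jh_j^2\ge m/8.\tag{9}$$

**Step 3: a branching process.** We attach a random cell $A_v\in\mathcal A_{|v|}$ to each binary string $v$ of length at most $m$. The empty string receives the set of all leaves.

Given $A_v$ with $|v|=j<m$, choose a cell $B_v\in\mathcal B_j$ inside $A_v$. Then choose $A_{v0},A_{v1}\in\mathcal P(B_v)$ independently. Every choice uses fresh randomness, with probabilities proportional to size.

Let $x_v$ be the common prefix of length $\ell_j$ of the leaves in $B_v$. Finally, for every $v$ of length at most $m$, choose $y_v\in A_v$ uniformly and independently.

Conditional on $B_v$, the processes below the two children of $v$ are independent, and $y_p$ is uniform in $B_v$ for every proper extension $p$ of $v$. Also, $B_v$ is distributed as the $\mathcal B_j$-cell of a uniform leaf.

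Say that $v$ *splits* if $g(x_v,y_{v0})\ne g(x_v,y_{v1})$. This has probability $\mathbb E[2\pi_j(1-\pi_j)]$.

For $p\not\preceq v$, let $q(v,p)$ be the shortest prefix of $p$ that is not a prefix of $v$. Call an ordered pair $(v,v')$ of incomparable strings of length less than $m$ *faulty* if some child $p$ of $v'$ satisfies
$$g(x_v,y_p)\ne g(x_v,y_{q(v,p)}).$$

Each such pair is faulty with probability at most $2\varepsilon$. To see this, fix $p$ and condition on $B=B_{v\wedge v'}$. The leaves $y_p$ and $y_{q(v,p)}$ lie in one class of $\mathcal P(B)$, so they are $B$-close. The node $x_v$ is a prefix of $y_{v0}$, which is uniform in $B$ and independent of those two leaves. So each of the two choices of $p$ contributes at most $\varepsilon$.

**Step 4: a random ordering.** For every string of length less than $m$, label its two children $0$ and $1$ in a uniformly random order, independently of everything else. Write $o(q)$ for the label of $q$.

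Call a string $v$ of length less than $m$ *selected* if $g(x_v,y_q)=o(q)$ for every $q$ that is not a prefix of $v$ but whose parent is. These $q$ are the two children of $v$ and the siblings of its nonempty prefixes.

Condition on the process of Step 3. A string $v$ can be selected only if it splits. In that case, selection prescribes the labelling at each of its $|v|+1$ prefixes, and so has probability $2^{-|v|-1}$. By (9), the expected number of selected strings is at least $m/16=k$.

Now consider ordered incomparable pairs $(v,v')$ with $|v|=j$, $|v'|=j'$ and $|v\wedge v'|=i$. There are $2^{j+j'-i-1}$ of them. Together, $v$ and $v'$ have $j+j'-i+1$ prefixes. So, conditional on Step 3, both are selected with probability at most $2^{-(j+j'-i+1)}$.

Faultiness depends only on Step 3. Summing over $i,j,j'$, the expected number of faulty pairs of selected strings is at most $m^3\cdot\frac14\cdot2\varepsilon=\frac12$.

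In some outcome, therefore, the number of selected strings minus the number of faulty selected pairs is at least $k-\frac12$, and hence at least $k$. Delete one member of each such pair. We obtain a set $V$ of $k$ selected strings containing no faulty pair.

**Step 5: reading off the ladder.** Let $v,v'\in V$, and let $p$ be a child of $v'$ with $p\not\preceq v$. Then
$$g(x_v,y_p)=g(x_v,y_{q(v,p)})=o(q(v,p)).\tag{10}$$
The second equality holds because $v$ is selected. For the first there are three cases:

- If $v\preceq v'$, it follows from (P).
- If $v'$ is a proper prefix of $v$, then $q(v,p)=p$.
- If $v$ and $v'$ are incomparable, it holds because $(v,v')$ is not faulty.

Draw the tree of strings of length at most $m$ with the children labelled $0$ on the left. Order the strings from left to right, placing each between its left and right subtrees. Then (10) says that $g(x_v,y_p)=1$ exactly when the subtree at $p$ lies to the right of $v$.

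List $V$ in this order as $v_1,\dots,v_k$. If $j<k$ and $v_{j+1}$ lies in the right subtree of $v_j$, let $p_j$ be the left child of $v_{j+1}$. Otherwise let $p_j$ be the right child of $v_j$.

The subtree at $p_j$ lies to the right of $v_j$ and, when $j<k$, to the left of $v_{j+1}$. In particular it contains no member of $V$, so (10) applies to every $v_i$ and $p_j$. Hence
$$g(x_{v_i},y_{p_j})=1\iff i\le j.$$
This is a $k$-ladder. ∎
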